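\documentclass{amsart}

\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{eucal}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Div}{div}
\newcommand{\stack}[1]{\mathcal{#1}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Singular chains on the volume-preserving Haefliger stack}
\author{Claude}
\date{Autonomous unpublished manuscript}

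\begin{abstract}
We study the singular simplicial set of the topological stack which classifies
codimension $n$ foliations of class $C^r$ with a transverse volume form. For
$n\geq 3$ and every finite $r>1$ we prove that its homotopy group in degree $n+2$
has uncountable rank, even modulo the classes of higher regularity. It follows
that the discrete group of compactly supported volume-preserving $C^r$
diffeomorphisms of any manifold of dimension at least three has uncountable
second homology. The classes are detected by a counting argument combined with a
conservation law on the leaves.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{S:Intro}

Coyne and Noohi \cite{CN} attach to a topological stack $\stack{X}$ a simplicial set
$\sing(\stack{X})$, and show that for a Serre stack it is a model of the homotopy
type. One would next like to know this homotopy type for the stacks that come from
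geometry. The oldest examples are those of Haefliger \cite{Ha}, whose homotopy
groups classify singular foliations of spheres up to concordance. This paper is
about the one which classifies foliations with a transverse volume form.

Fix $n\geq 3$. For $1<r\leq\infty$, let $\Gamma^r$ be the groupoid of germs of local
$C^r$ diffeomorphisms of $\R^n$ with Jacobian determinant $1$, and put
$\stack{V}^r=[\R^n/\Gamma^r]$. We consider two questions: the homotopy group of
$\sing(\stack{V}^r)$ in degree $n+2$, and the second homology of the corresponding
groups of diffeomorphisms.

\medskip\noindent
{\bf The homotopy group in degree $n+2$.} Let $F\Gamma^r$ be the homotopy fiber of
the map $\sing(\stack{V}^r)\to B\mathrm{SL}_n(\R)$ given by the normal bundle. The
transverse volume defines a map $F\Gamma^r\to K(\R,n)$. For $r=\infty$ it is an
isomorphism on homotopy groups in degrees up to $n+1$, by work of Haefliger,
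Thurston and McDuff \cite{Ha,Th,Mc2}. The secondary classes of Hurder \cite{Hu}
prevent this from continuing through degree $n+3$. Thus, what remains of the
Haefliger--Thurston connectivity conjecture in the volume-preserving case is the
vanishing of $\pi_{n+2}$ (see \cite{Na}, Section 2).

The available evidence favors vanishing. The continuous second cohomology of the
Lie algebra of exact divergence free vector fields comes entirely from the de Rham
cohomology of the manifold \cite{JRV}. Moreover, if the volume form is dropped,
Tsuboi \cite{Ts1,Ts2} proved that the framed Haefliger space is contractible for
$r=1$, and that for each finite $r$ it is $(n+2)$-connected once $n$ is large. Our
first main result (\cref{T:homotopy}) shows that with the volume form the group is
nonzero, for every $n$ and every finite $r>1$.

\begin{theorem}\label{T:main1}
Let $n\geq 3$ and $1<r<s\leq\infty$. Then, the cokernel of
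\[\pi_{n+2}\sing(\stack{V}^s)\to\pi_{n+2}\sing(\stack{V}^r)\]
has uncountable rank. In particular, $\pi_{n+2}(F\Gamma^r)$ has uncountable rank.
\end{theorem}

Here $r$ may be an integer or not. For large $n$, Tsuboi's theorem says that all
these framed classes die when the volume form is forgotten. So they are invariants
of the transverse measure which its cohomology class does not see.

\medskip\noindent
{\bf Discrete groups of diffeomorphisms.} Nariman (\cite{Na}, Section 2) states the
problem as a question about groups: in dimension at least three, does the group
of smooth volume-preserving diffeomorphisms have the same second homology with the
discrete topology as with the usual one? For a closed manifold the latter is
countable, so the question predicts that a ball contributes only countably many
classes. In finite regularity this fails (\cref{T:groups}).

\begin{theorem}\label{T:main2}
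Let $M$ be a manifold of dimension at least three with a volume form $\omega$, and
let $1<r<\infty$. Then, the diffeomorphisms supported in a ball contribute a subspace
of uncountable dimension to the homology $H_2(\Diff^r_c(M,\omega);\Q)$ of the
discrete group.
\end{theorem}

We do not settle the case $r=\infty$, for which the question was originally asked,
nor the case $r=1$. \cref{R:smooth} explains where the proof stops.

\medskip\noindent
{\bf How the classes are detected.} We use pairs of almost commuting
diffeomorphisms made of many small bumps with arbitrary signs. Suppose that the
resulting cycles all bound, with bounded complexity. Counting shows that changing
one sign produces, on average, a square summable cocycle on a leaf of the bounding
chain. The cup square of this cocycle is nonzero on the boundary, so it must escape
to infinity along the leaf. An inequality for matrices of determinant one
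(\cref{L:wedge}) shows that it cannot.

Several ingredients are borrowed. Counting functions of finite smoothness goes back
to Vitushkin \cite{Vi} and Kolmogorov--Tikhomirov \cite{KT}. The use of the cup
square is modeled on the fact that flat connections which extend over a
$3$-manifold are isotropic for Goldman's form \cite{Go}. Placing diffeomorphisms in
shrinking balls is a device of Mather \cite{Ma} and Tsuboi, and the principle that a
function has little energy at most scales is as in Dorronsoro \cite{Do}. What
\cref{L:wedge} supplies is a substitute for an invariant quadratic form, which
Goldman's construction needs and which we do not have.

\medskip
Here is the plan of the paper. After fixing notation in \cref{S:Notation}, we
describe in \cref{S:Stack} the chains with which we compute, following Moerdijk and
Crainic. \cref{S:Comm} contains two lemmas on commutators, which are used to close
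up almost commuting pairs to cycles. In \cref{S:Fillings} we introduce
\emph{fillings} and \emph{test pairs}. The estimates on which everything rests are
collected in \cref{S:Lemmas}. We use them in \cref{S:Flux} to show that test pairs
have no fillings of bounded complexity, and we deduce the main results in
\cref{S:Main}.

\section{Notation and terminology}\label{S:Notation}

\subsection{Regularity}
Throughout, $n\geq3$ and $1<r<\infty$. When $r$ is not an integer, $C^r$ is the
H\"older class. We fix $s$ with $r<s<2r-1$; it is enough to prove \cref{T:main1} for
such $s$. A map is \emph{conservative} if its Jacobian determinant is $1$. The Sobolev
spaces based on $L^2$ are denoted by $H^k$.

\subsection{Boxes and groups}
A \emph{box} is a product of $n$ bounded open intervals with rational endpoints. We
put $Q=(-2,2)^n$, and fix $\chi\in C^\infty_c(Q)$ equal to $1$ near $[-1,1]^n$. The
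closed balls of radius $1/2$ and $1/4$ about the origin are $B$ and $B'$. We write
$G^r$ for the discrete group of conservative $C^r$ diffeomorphisms of $Q$ supported
in $B$, and $[a,b]=aba^{-1}b^{-1}$.

\subsection{Chains}
In the nerve $N\mathsf{C}$ of a category, $(f_1,\dots,f_p)$ is the simplex
$U_0\to\dots\to U_p$ in which $f_1$ comes first. For a covariant functor $F$ we put
\[C_p(\mathsf{C};F)=\bigoplus_{U_0\to\dots\to U_p}F(U_0),\]
with the usual boundary $\partial$; the zeroth face pushes the coefficient forward
along $f_1$. The \emph{rank} of an abelian group $A$ is $\dim_\Q A\otimes\Q$.

\section{Chains on the Haefliger stack}\label{S:Stack}

\subsection{The embedding category}
The stack $\stack{V}^r$ is \'etale, hence Serre, and $\sing(\stack{V}^r)$ has the weak
homotopy type of Haefliger's space $B\Gamma^r$ (\cite{CN}, Theorem 1.1). The arrows
of $\Gamma^r$ do not form a Hausdorff space, which is a standing convention in
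\cite{CN}; see \cite{Ca} for the homotopy type of \'etale stacks without it.

Let $\E^r$ be the category whose objects are the boxes and whose morphisms are the
conservative $C^r$ embeddings. Moerdijk \cite{Mo} proved that the classifying space
of an \'etale groupoid is weakly equivalent to the nerve of its category of
embeddings, formed with any basis of contractible open sets. So
$\sing(\stack{V}^r)\sim N\E^r$, compatibly with change of $r$. All our arguments take
place in $N\E^r$.

\subsection{Coefficients}
We use the \v{C}ech--de Rham complex of \cite{CM}. Let $\Omega^q(U)$ be the space of
compactly supported $q$-forms on $U$ which, together with their distributional
exterior derivative, are continuous. This is a covariant functor on $\E^r$, and
$\Omega^0=C^1_c$. By the Poincar\'e lemma, integration is a quasi-isomorphism
$\Omega^\bullet(U)\to\R[-n]$ for every box. Hence, the total complex of
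$C_p(\E^r;\Omega^q)$, graded by $p-q$, has homology $H_{*+n}(N\E^r;\R)$. Projecting to
$q=0$ gives a linear map
\[\kappa:H_{n+2}(N\E^r;\R)\to H_2(\E^r;C^1_c).\]

\begin{lemma}\label{L:resolution}
Let $\mathsf{U}$ be an open cover of a manifold $V$, ordered by inclusion, in which
the intersection of any two members is a union of members. Then,
$C_*(\mathsf{U};\Omega^q)\to\Omega^q(V)$ is a resolution.
\end{lemma}

\begin{proof}
Take a cycle of the augmented complex and a point $x\in V$. Choose a member
$W\ni x$ lying in the initial set of every term whose coefficient has $x$ in its
support. Multiply the cycle by a smooth function supported in a small enough
neighborhood of $x$. The result is the boundary of the chain obtained by
prefixing $W$ to each term. Now sum over a partition of unity.
\end{proof}

\subsection{Spheres from cycles of the group}
If $z$ is a $2$-cycle of $G^r$, then $z\otimes\chi$ is a cycle in $C_2(\E^r;C^1_c)$,
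because $G^r$ fixes $\chi$.

\begin{prop}\label{P:sphere}
For every integral $2$-cycle $z$ of $G^r$, the class $[z\otimes\chi]$ is a real
multiple of the image under $\kappa$ of a spherical class.
\end{prop}

\begin{proof}
Let $\mathsf{F}$ be the poset of boxes other than $Q$ each of whose factors is
$(-2,-1)$, $(-2,2)$ or $(1,2)$. It is the poset of proper faces of a cube, so
$|N\mathsf{F}|=S^{n-1}$. We have $g\iota=\iota$ for $g\in G^r$ and $\iota$ the inclusion
of a member of $\mathsf{F}$ in $Q$. So $\mathsf{F}$, $Q$ and $G^r$ span a subcategory of
$\E^r$ whose nerve is the join $N\mathsf{F}*NG^r$. The class of $z$ comes from a closed
oriented surface, and the join of $S^{n-1}$ with such a surface is homotopy
equivalent to a wedge of spheres. Therefore, $[S^{n-1}]*z$ is spherical.

The form $d\chi$ is supported in the union of the members of $\mathsf{F}$. By
\cref{L:resolution}, it is the augmentation of a total cycle
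$\zeta=\zeta_0+\dots+\zeta_{n-1}$ with $\zeta_p\in C_p(\mathsf{F};\Omega^{p+1})$. With the
appropriate sign, $z\otimes\chi\pm\zeta*z$ is then a total cycle. Its component in
$\Omega^0$ is $z\otimes\chi$, and its integral is $\pm(\int\zeta_{n-1})*z$. Finally,
$\int\zeta_{n-1}$ is an $(n-1)$-cycle of $N\mathsf{F}$, so it is a multiple of
$[S^{n-1}]$.
\end{proof}

\section{Commutators}\label{S:Comm}

\subsection{Potentials}
A \emph{potential} is a compactly supported bivector field $\beta_t$ on $\R^n$,
depending smoothly on $t\in[0,1]$. The vector field $\Div\beta_t$, with components
$\sum_i\partial_i\beta_t^{ij}$, is divergence free, and $\Div$ commutes with conservative
diffeomorphisms. Let $g_t$ be its flow. We write $\fl{\beta}=g_1$ and
$\bar\beta=\int_0^1\beta_t\,dt$. We have
\begin{equation}\label{Eq:product}
\fl{\beta}\fl{\beta'}=\fl{\beta_t+(g_t)_*\beta'_t},\qquad
\fl{\beta}^{-1}=\fl{-(g_t^{-1})_*\beta_t}.
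\end{equation}

Now let everything depend on a parameter $R\to\infty$. We say that $\beta$, and also
$\fl\beta$, has \emph{order $p$} if $R^p\beta_t(x/R)$ is bounded in every
$C^k([0,1]\times\R^n)$. Suppose $p>2$. In the coordinate $Rx$, the vector field is
$O(R^{2-p})$ in every $C^k$, and hence so is $g_t-\id$. Therefore, if $\beta'$ has order
$p'$, then $(g_t)_*\beta'-\beta'$ has order $p+p'-2$.

\begin{lemma}\label{L:abelian}
Let $2<p\leq q\leq 2p-2$. The diffeomorphisms of order $p$ form a group, and those
of order $q$ form a normal subgroup. In the quotient, the class of $\fl\beta$ is an
additive function of $\bar\beta$, which vanishes when $\bar\beta$ has order $q$.
\end{lemma}

\begin{proof}
By \eqref{Eq:product} and the estimate above, it is enough to show that
$\fl\beta\fl{\bar\beta}^{-1}$ has order $2p-2$. Let $g_{t,\sigma}$ be the flow of the
potential $\bar\beta+\sigma(\beta_t-\bar\beta)$. By variation of constants, the isotopy
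$\sigma\mapsto g_{1,\sigma}g_{1,0}^{-1}$ has the potential
\[\int_0^1(g_{1,\sigma}g_{t,\sigma}^{-1})_*(\beta_t-\bar\beta)\,dt.\]
This differs by order $2p-2$ from $\int_0^1(\beta_t-\bar\beta)\,dt=0$.
\end{proof}

\subsection{Pairs which almost commute}

\begin{lemma}\label{L:commutator}
For every $k_0$ there is an integer $N$, depending only on $n,r,s,k_0$, with the
following property. Let $a$ and $b$ have potentials of order $r+1$, supported in a
fixed compact subset of an open ball. Then,
\[[a,b]=[g_1,h_1]\cdots[g_N,h_N]\,\fl{\beta},\]
where $g_i$, $h_i$ and $\beta$ are smooth and supported in the ball, the $g_i$ and $h_i$
are conservative and tend to $\id$ in $C^s$, and $\beta\to0$ in $C^{k_0}$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By \cref{L:abelian}, $[a,b]$ has order $2r$. Choose $\delta>0$ with $5\delta\leq2r-2$ and
$s+1+2\delta<2r$, and an integer $m$ with $m\delta\geq1+\delta$. We show how to pass from
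an element $\fl\gamma$ of order $p\geq2r$ to one of order $p+\delta$.

Let $\phi$ be a smooth probability density with small support, and put
$\phi_i(x)=R^{in\delta}\phi(R^{i\delta}x)$. Then $\bar\gamma-\phi_m*\bar\gamma$ has order
$p+\delta$. For $0\leq i<m$ we have $\phi_{i+1}-\phi_i=\sum_l\partial_lL_{il}$, where
\[L_{il}(x)=\int_{R^{i\delta}}^{R^{(i+1)\delta}}\mu^{n-1}x_l\,\phi(\mu x)\,d\mu .\]
The $L^1$ norm of $L_{il}$ is $O(R^{-i\delta})$, and that of its second derivatives is
$O(R^{(i+1)\delta})$. Put $\eta_i=R^{-(i+2)\delta}$ and
$\gamma_{il}=\eta_i^{-1}L_{il}*\bar\gamma$. Then $\gamma_{il}$ has order $p-2\delta$, and Taylor's
formula shows that
\[\gamma_{il}(\,\cdot+\eta_ie_l)-\gamma_{il}-\partial_lL_{il}*\bar\gamma\]
has order $p+\delta$. Let $\tau_{il}$ be the time $\eta_i$ map of a fixed divergence free
field which is supported in the ball and equals $-e_l$ near all the supports
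involved. Then $\tau_{il}\fl{\gamma_{il}}\tau_{il}^{-1}=\fl{\gamma_{il}(\,\cdot+\eta_ie_l)}$. Since
$2(p-2\delta)-2\geq p+\delta$, \cref{L:abelian} gives
\[\fl\gamma=\prod_{i,l}[\tau_{il},\fl{\gamma_{il}}]\cdot\fl{\phi_0*\bar\gamma}\cdot\fl{\gamma'},\]
with $\gamma'$ of order $p+\delta$. Here $\tau_{il}\to\id$ and $\phi_0*\bar\gamma\to0$ in every
$C^k$, while $\|\fl{\gamma_{il}}-\id\|_{C^s}=O(R^{s+1-p+2\delta})\to0$.

Repeat this step until the order exceeds $k_0$. The number of steps is known in
advance, so the support of $\phi$ can be taken small enough for all supports to stay
in the ball. Move the factors $\fl{\phi_0*\bar\gamma}$ to the right, conjugating the
commutators which they pass, and combine them with the last remainder using
\eqref{Eq:product}.
\end{proof}

We recall Thurston's theorem: for $n\geq3$, the identity component of the group of
compactly supported smooth volume-preserving diffeomorphisms of an open ball is
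perfect (\cite{Th}; see also \cite{Ba}, Chapter 5, and \cite{Mc1}).

\begin{lemma}\label{L:Baire}
There are $k_0$ and $\epsilon_0>0$ such that $[G^s,G^s]$ contains every uniform limit of
diffeomorphisms $\fl\beta$ with $\beta$ supported in $B'$ and $\|\beta\|_{C^{k_0}}\leq\epsilon_0$.
\end{lemma}

\begin{proof}
Consider the smooth conservative diffeomorphisms supported in $B$ which, together
with their inverses, have $C^{\lceil s\rceil+1}$ norm at most $m$. Their closure in
$C^1$ is a compact subset of $G^s$. Let $A_m$ be the compact set of products of $m$
commutators of its elements. By Thurston's theorem, the closed sets
$\{\beta:\fl\beta\in A_m\}$ cover the Fr\'echet space of potentials supported in $B'$. By
Baire's theorem, one of them has an interior point $\beta_0$. It follows from
\eqref{Eq:product} that $\fl{\beta_0}\fl\beta\in A_m$ for all $\beta$ near $0$. So these
$\fl\beta$ lie in $A_m^{-1}A_m$, which is a compact subset of $[G^s,G^s]$.
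\end{proof}

\section{Fillings and test pairs}\label{S:Fillings}

\subsection{Fillings}
Fix a countable set $\mathcal{Y}$ of morphisms of $\E^r$. We call a morphism
\emph{inert} if it is of class $C^s$ or belongs to $\mathcal{Y}$.

\begin{defn}\label{D:filling}
A \emph{filling} of a pair $a,b\in G^r$ is a chain $\Theta\in C_3(\E^r;C^1_c)$, together
with an expression
\begin{equation}\label{Eq:filling}
\partial\Theta=\big((b,a)-(a,b)\big)\otimes\chi+\sum_i(f_i,f_i')\otimes\varphi_i
\end{equation}
in which every $f_i'$ is inert.
\end{defn}

Let $K$ be the finite semi-simplicial set made of the simplices in $\Theta$ and in
\eqref{Eq:filling}, and their faces. Write $f_e$ for the embedding belonging to an
edge $e$ of $K$. There are integers $M$ and $M'$ for which the following hold, where
for a box $U$ we put $U_k=\{x\in U:\operatorname{dist}(x,\partial U)>1/(kM)\}$.
\begin{itemize}
\item[(1)] Each coefficient has $C^1$ norm at most $M$. Its support, and the images
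of the support at the other vertices of its simplex, lie in the respective sets
$U_1$.
\item[(2)] Each $f_e$ has $C^r$ norm at most $M'$ on $U_4$. The edges $f_i'$ which are
not in $\mathcal{Y}$ have $C^s$ norm at most $M'$ there.
\end{itemize}
A \emph{type} of the filling consists of: $K$ up to isomorphism; the box at each
vertex; a marking of the simplices named in \eqref{Eq:filling}; the actual morphism
$f_i'$ whenever it is in $\mathcal{Y}$; and such integers $M,M'$. There are only countably
many types. From now on, the \emph{inert edges} of $K$ are the $f_i'$.

A \emph{path} is a sequence of edges of $K$, each traversed forwards or backwards.
It is \emph{defined at $x$} if the maps $f_e^{\pm1}$ can be applied to $x$ in succession,
with all the points visited lying in the sets $U_2$. The $f_e$ are injective and
conservative, so (2) and the inverse function theorem give the following. If a
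path $w$ of length at most $\ell$ is defined at $x$, then the composite, also
written $w$, exists on a ball about $x$ and is bounded there in $C^{\min(r,2)}$. The
radius and the bound depend only on $\ell$ and the type.

\subsection{Test pairs}
Fix vector fields $u$ and $v$ which are divergences of smooth bivector fields
supported in $(0,1)^n$, and a function $\psi\in C_c^\infty(\R^n)$, such that
\begin{equation}\label{Eq:independent}
\Big(\int\psi u\Big)\wedge\Big(\int\psi v\Big)\neq0 .
\end{equation}
For example, take the bivector fields $f\,e_1\wedge e_2$ and $f'e_1\wedge e_2$, where $f$ and
$f'$ have integral $1$ and disjoint supports, and let $\psi$ be $x_2$ near the first
support and $x_1$ near the second.

Let $W\subset B'$ be a closed cube of side $\rho$, and let $0<\theta<1$. Take an integer
$\nu\geq2$ and a large $R$ with $\rho R$ an integer. For $j=1,\dots,\nu$ put $R_j=\nu^jR$, and
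cut $W$ into $D_j=(\rho R_j)^n$ cubes, the \emph{cells of scale $j$}. For such a cell $c$,
with lowest corner $x_c$, put $u_c(x)=u(R_j(x-x_c))$. A \emph{sign vector} $\eps$ assigns
$\eps_c=\pm1$ to every cell of every scale. We put
\[u^\eps=\alpha\sum_{j=1}^\nu R_j^{-r}\sum_{\substack{c\text{ active}\\ \text{of scale }j}}\eps_cu_c ,\]
and define $v^\eps$ in the same way, with the same signs. Here $\alpha$ and the active
cells are as follows.
\begin{itemize}
\item[-] If $r$ is not an integer, $\alpha=\theta$ and every cell is active.
\item[-] If $r$ is an integer, $\alpha=\theta\nu^{-1/2}$. A cell $c$ of scale $j$ is active
if the terms of scale less than $j$ in $(u^\eps,v^\eps)$ add up to a function whose $r$-th
derivative at $x_c$ has norm at most $C_0\theta$. The constant $C_0$ is chosen below.
\end{itemize}
The \emph{test pair} $(a^\eps,b^\eps)$ consists of the time one maps of $u^\eps$ and $v^\eps$.
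Probabilities will refer to the uniform distribution on sign vectors.

\begin{lemma}\label{L:test}
For suitable $C_0$ and $C$, depending only on $n,r,u,v$, the following hold.
\begin{itemize}
\item[(i)] Every cell is active with probability at least $99/100$.
\item[(ii)] The $C^r$ norms of $u^\eps$ and $v^\eps$ are at most $C\theta$.
\item[(iii)] For fixed $\nu$ and $R\to\infty$, uniformly in $\eps$, the map $a^\eps$ has order
$r+1$ and $\|a^\eps-\id-u^\eps\|_{C^k}=O(R^{k+1-2r})$ for every $k$. The same holds for $b^\eps$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose $r$ is an integer. At a given point, the contributions of the successive
scales to the $r$-th derivative are martingale differences of size $O(\alpha)$. Their
partial sums have second moment $O(\nu\alpha^2)=O(\theta^2)$, so Chebyshev's inequality gives
(i) for large $C_0$. For (ii), let $j$ be the last scale at which a point $x$ lies in an
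active cell. The scales below $j$ contribute at most $C_0\theta$ to the $r$-th derivative
at the corner of that cell, and their contribution varies by
$O(\alpha\sum_{i<j}R_i/R_j)=O(\alpha)$ across it. Scale $j$ adds $O(\alpha)$. The lower
derivatives are bounded by geometric series.

If $r=k+\sigma$ with $0<\sigma<1$, then (i) is trivial, and the $k$-th derivatives at $x$
and $y$ differ by at most
$C\theta\sum_jR_j^{-\sigma}\min(1,R_j|x-y|)\leq C'\theta|x-y|^\sigma$.

For (iii), note that in the coordinate $Rx$ the vector field is $O(R^{1-r})$ in every
$C^k$, so its time one map differs from $\id$ plus the field by $O(R^{2-2r})$.
\end{proof}

In particular, $\|a^\eps-\id\|_{C^r}$ and $\|b^\eps-\id\|_{C^r}$ are at most $2C\theta$ for large $R$.

\section{Counting lemmas}\label{S:Lemmas}

This section contains the four estimates needed in \cref{S:Flux}. They can be read
independently of one another.

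\subsection{Isolating one sign}
We use Talagrand's inequality \cite{Ta}: if $g$ is a convex $1$-Lipschitz function
on $\R^D$, then the proportion of points of $\{\pm1\}^D$ at which $g$ differs from its
median by at least $t$ is at most $4e^{-t^2/16}$.

\begin{lemma}\label{L:regression}
Let $\mathcal{S}\subseteq\{\pm1\}^D$ be nonempty. There are an orthogonal projection $P$ of
$\R^D$ of corank at most $C(1+\log(2^D/|\mathcal{S}|))$, with $C$ absolute, and functions
$m_1,\dots,m_D:\mathcal{S}\to\R$, such that
\[\sum_{\eps\in\mathcal{S}}m_c(\eps)=0,\qquad\sum_{\eps\in\mathcal{S}}m_c(\eps)\,\eps=Pe_c ,\]
and such that, for every map $F$ from $\mathcal{S}$ to a Hilbert space,
\[\sum_{c=1}^D\Big\|\sum_{\eps\in\mathcal{S}}m_c(\eps)F(\eps)\Big\|^2\leq8\max_{\mathcal{S}}\|F\|^2 .\]
\end{lemma}

\begin{proof}
Let $\bar\eps$ and $V$ be the mean and the covariance matrix of the uniform measure on
$\mathcal{S}$. Let $P$ project onto the eigenvectors of $V$ with eigenvalue at least $1/8$,
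and let $d$ be its corank. Put $g(\eps)=|(1-P)(\eps-\bar\eps)|$. The mean of $g^2$ on $\mathcal{S}$ is
at most $d/8$, so $g\leq\sqrt d/2$ on half of $\mathcal{S}$. On the whole cube the mean of
$g^2$ is at least $d$. By Talagrand's inequality, the median is at least $\sqrt d-C$, and
$g\leq\sqrt d/2$ on a proportion at most $Ce^{-d/C}$ of the cube. This bounds $d$.

Put $m_c(\eps)=|\mathcal{S}|^{-1}\langle V^{-1}Pe_c,\eps-\bar\eps\rangle$, the inverse being taken on
the image of $P$. The two identities are immediate. The sum to be estimated is the
square of a Hilbert--Schmidt norm, so we may compute it in an orthonormal basis
$v_i$ of eigenvectors in the image of $P$, with eigenvalues $\lambda_i$. The functions
$\lambda_i^{-1/2}\langle v_i,\eps-\bar\eps\rangle$ are orthonormal on $\mathcal{S}$, and $\lambda_i^{-1}\leq8$.
Bessel's inequality finishes the proof.
\end{proof}

\subsection{Counting maps}
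We consider vector valued functions on a fixed flat $n$-torus. By \cite{KT}, a
bounded subset of $C^t$ can be covered by $\exp(C\epsilon^{-n/t})$ sets of diameter $\epsilon$
in the uniform norm. We also need a version adapted to one scale. Put
$\gamma=\min(1,r-1)$, and for $\Lambda\geq1$ and $\alpha>0$ define
\begin{align*}
E_\Lambda(f)&=\sum_{k\neq0}|\hat f(k)|^2\,|k|^{2r}\min\Big(\frac{|k|}{\Lambda},\frac{\Lambda}{|k|}\Big)^{\gamma},\\
\|f\|_\Lambda^2&=\alpha^{-2}\Lambda^{2r+n}\int\big(|f|^2+\Lambda^{-2}|\nabla f|^2\big).
\end{align*}
Thus, $\|f\|_\Lambda$ is the $H^1$ norm of the rescaled function $\alpha^{-1}\Lambda^rf(t/\Lambda)$.

\begin{lemma}\label{L:cover}
Let $\mathcal{B}$ be a bounded subset of $C^r$, and let $\theta$, $\alpha$ and $R_j$ be as in
\cref{S:Fillings}.
\begin{itemize}
\item[(i)] There is $C_1$, depending only on $\mathcal{B}$ and $\theta$, such that every
$f\in\mathcal{B}$ satisfies $E_{R_j}(f)\leq C_1\alpha^2$ for all but at most $\nu/10$ values of $j$.
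\item[(ii)] For every $\delta>0$ there is $C_\delta$, independent of $\alpha$, such that for all
large $\Lambda$ the set $\{f\in\mathcal{B}:E_\Lambda(f)\leq C_1\alpha^2\}$ is covered by $e^{\delta\Lambda^n}$ sets
of diameter at most $C_\delta\Lambda^{n/2}$ for $\|\cdot\|_\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On $\mathcal{B}$, the sum of $|\hat f(k)|^2$ over a dyadic shell $|k|\asymp2^i$ is
$O(2^{-2ir})$. So $E_\Lambda$ is bounded, which is the claim when $r$ is not an integer. If
$r$ is an integer, then $\sum_jE_{R_j}(f)\leq C\|f\|_{H^r}^2$, and $\alpha^2=\theta^2/\nu$.

(ii) Let $0<\lambda<1$. Since $2r-\gamma\geq2$, the frequencies $|k|>\lambda\Lambda$ contribute at most
$C(\lambda)\Lambda^n$ to $\|f\|_\Lambda^2$, so they need not be subdivided. The shell
$2^{-i-1}\lambda\Lambda<|k|\leq2^{-i}\lambda\Lambda$ has $O((2^{-i}\lambda\Lambda)^n)$ frequencies. In it, $f$ lies in a
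ball of radius $C(2^i/\lambda)^{r+1}\Lambda^{n/2}$ for $\|\cdot\|_\Lambda$, which we cover by sets of
diameter $2^{-i}\Lambda^{n/2}$. The logarithm of the total number of choices is at most
\[C\sum_{i\geq0}(2^{-i}\lambda\Lambda)^n\big(i+\log(C/\lambda)\big)\leq C'\lambda^n\log(C/\lambda)\,\Lambda^n .\]
The constant term adds $O(\log(\Lambda/\alpha))$. Now take $\lambda$ small.
\end{proof}

\subsection{Avoiding resonance}
A closed path in a filling might act as a translation by about the size of a cell.
Test pairs have many scales so that we can avoid this.

Given a filling and an integer $\ell$, call $(j,x)\in\{1,\dots,\nu\}\times W$ \emph{nonresonant}
if every closed path $w$ at the vertex $Q$, of length at most $\ell$ and defined at $x$,
satisfies one of the conditions
\begin{itemize}
\item[(a)] $R_j|w(x)-x|\geq\nu^{1/3}$;
\item[(b)] $R_j|w(x)-x|\leq\nu^{-1/3}$ and $\|Dw(x)-1\|\leq1/\ell$.
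\end{itemize}

\begin{lemma}\label{L:resonance}
The resonant pairs form a proportion at most $C(1/\nu+1/R)$ of all pairs, where $C$
depends only on the type, $W$ and $\ell$.
\end{lemma}

\begin{proof}
There are finitely many $w$, so fix one. Since $R_{j+1}=\nu R_j$, for a given $x$ the
inequalities $\nu^{-1/3}<R_j|w(x)-x|<\nu^{1/3}$ hold for at most one $j$. It remains to
bound the measure of the set where $|w(x)-x|\leq1/R$ and $\|Dw(x)-1\|>1/\ell$. As $Dw$ is
uniformly H\"older, this set is covered by a bounded number of balls on each of which
some entry of $Dw-1$ has absolute value at least $1/(2n\ell)$. By Fubini's theorem, it
meets each ball in measure $O(1/R)$.
\end{proof}

\subsection{The wedge inequality}
For $A\in\mathrm{SL}_n(\R)$ and a vector field $X$ on $\R^n$, put
\[S_A(X)=A^{-1}\int X(At)\,\psi(t)\,dt\ \in\R^n .\]
This operator is not bounded uniformly in $A$. The point of the next lemma is that
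its exterior square is.

\begin{lemma}\label{L:wedge}
There is a constant $C$, unchanged when $\psi$ is translated, such that
\begin{align*}
|S_A(X)\wedge S_A(X')|&\leq C\,\|X\|_{H^2}\|X'\|_{H^2},\\
|S_A(X)\wedge S_A(X')|&\leq C\log(2+\|A^{-1}\|)\,\|X\|_{H^1}\|X'\|_{H^1}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\sigma_1\geq\sigma_2\geq\cdots$ be the singular values of $A^{-1}$, so that $A^{-1}$ has norm
$\sigma_1\sigma_2$ on $\Lambda^2\R^n$. Since $\det A=1$, we have
$\int X(At)\psi(t)\,dt=\int X\cdot(\psi\circ A^{-1})$. Hence, the left hand side is at most
$\sigma_1\sigma_2\,I_k\,\|X\|_{H^k}\|X'\|_{H^k}$, where
\[I_k=\|\psi\circ A^{-1}\|_{H^{-k}}^2=\int|\hat\psi(\xi)|^2\big(1+|A^{-\top}\xi|^2\big)^{-k}d\xi .\]
In suitable orthonormal coordinates, $|A^{-\top}\xi|^2\geq\sigma_1^2\xi_1^2+\sigma_2^2\xi_2^2$. Integrate
out the other variables, using the rapid decay of $\hat\psi$, and substitute
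$\eta_i=\sigma_i\xi_i$. This gives
\[I_k\leq\frac{C}{\sigma_1\sigma_2}\int_{\R^2}(1+|\eta|^2)^{-k}\big(1+|\eta|^2/\sigma_1^2\big)^{-2}d\eta .\]
The integral is bounded for $k=2$, and is $O(\log(2+\sigma_1))$ for $k=1$.
\end{proof}

\begin{rem}
For a general invertible $A$ the bound acquires the factor $|\det A|^{-1}$, which is
large for contractions. By Tsuboi's theorem, our argument has to fail for
diffeomorphisms which do not preserve volume, and this is the place where it does.
\end{rem}

\section{Test pairs have no bounded fillings}\label{S:Flux}

\begin{prop}\label{P:key}
Fix a type, a cube $W$, a number $\theta$, and $a_0,b_0\in G^r$ which are the identity near
$W$. There is $\nu$ such that, for arbitrarily large $R$, there are a sign vector $\eps$ and
$\eta>0$ with the following property: no pair in $G^r$ within uniform distance $\eta$ of
$(a_0a^\eps,b_0b^\eps)$ has a filling of the given type.
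\end{prop}

\begin{proof}
Suppose not. For each $\nu$ we may then take $R$ as large and $\eta$ as small as we like,
and choose for every $\eps$ a pair within distance $\eta$ of $(a_0a^\eps,b_0b^\eps)$ and a
filling of it of the given type. We let $\nu\to\infty$, with $R\to\infty$ and $\eta\to0$ so fast
that the terms written $o(1)$ below tend to zero. Constants do not depend on $\nu$.
We also fix a small $\mu>0$, to be specified in Step 4.

\medskip\noindent
{\bf Step 1. Large families of nearby fillings.}
Multiply each edge map of the filling chosen for $\eps$ by a fixed cutoff function
which is supported in $U_4$ and equals $1$ on $U_3$. Together, the results form a
vector valued function $f^\eps=(f^\eps_e)_e$ on a fixed large torus, and these functions
are bounded in $C^r$. Say that $\eps$ is \emph{calm at $j$} if $E_{R_j}(f^\eps)\leq C_1\alpha^2$, with
$C_1$ as in \cref{L:cover}(i).

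Choose $r'<r$ with $r'(2-1/r)>r$; this is possible since $r>1$. Let $\delta>0$. Partition
the sign vectors which are calm at $j$ into classes, so that two members $\eps,\eps'$ of a
class agree outside scale $j$, and $\xi=f^{\eps'}-f^\eps$ satisfies
\begin{equation}\label{Eq:class}
\|\xi\|_{R_j}^2\leq C_2D_j,\qquad\|\xi\|_\infty\leq R_j^{-r'},\qquad
\|\xi_e\|_\infty\leq R_j^{-(r+s)/2}\ \text{ for inert }e .
\end{equation}
We can do this with at most $e^{2\delta D_j}$ classes for each choice of the signs outside
scale $j$, and with $C_2$ depending on $\delta$. Indeed, the first condition costs a factor
$e^{\delta D_j}$ by \cref{L:cover}(ii). The other two cost $e^{o(D_j)}$ by \cite{KT}, because
$r'<r$ and $(r+s)/2<s$; for inert edges in $\mathcal{Y}$ we have $\xi_e=0$.

Call $j$ \emph{good} for $\eps$ if $\eps$ is calm at $j$, its class has at least
$2^{D_j}e^{-3\delta D_j}$ members, and at least $9/10$ of the cells of scale $j$ are active.
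The first condition fails for at most $\nu/10$ values of $j$. The probability that the
first holds and the second fails is at most $e^{-\delta D_j}$. The third fails with
probability at most $1/10$, by \cref{L:test}(i). So we can fix a sign vector $\eps$ for
which at least half of the scales are good. From now on, $f_e$ refers to the filling
chosen for this $\eps$. We take $\delta$ so small that, for good $j$, the projection given by
\cref{L:regression} for the class of $\eps$ has corank at most $\mu D_j$.

\medskip\noindent
{\bf Step 2. The response to one cell.}
Let $j$ be good, and let $\mathcal{S}$ be the class of $\eps$. Its members have the same
active cells at scale $j$. For a function $\xi=(\xi_e)_e$ and a vector $p\in\R^{D_j}$, define
the \emph{defect} of $(\xi,p)$ to be the following list of functions.
\begin{itemize}
\item[(1)] For each triangle of $K$, with edges $01$, $12$ and $02$, the function
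\[\xi_{02}-\xi_{12}\circ f_{01}-(Df_{12}\circ f_{01})\,\xi_{01}\]
on the set of $x$ for which $x$ and $f_{01}(x)$ lie in the respective sets $U_2$.
\item[(2)] For each inert edge $e$, the function $\xi_e$ on $U_2$.
\item[(3)] The functions $\xi_a-\alpha R_j^{-r}\sum_cp_cu_c$ and $\xi_b-\alpha R_j^{-r}\sum_cp_cv_c$ on
$Q_2$, the sums being over the active cells of scale $j$.
\end{itemize}
The defect is linear in $(\xi,p)$. We claim that for $\eps'\in\mathcal{S}$ the defect of
$(f^{\eps'}-f^\eps,\eps'-\eps)$ is $o(\alpha R_j^{-r})$ in the uniform norm.

For (1), both fillings satisfy $f_{02}=f_{12}f_{01}$. By Taylor's formula and the
interpolation inequality $\|\nabla\xi\|_\infty\leq C\|\xi\|_\infty^{1-1/r}$, the function is bounded by
\[\|\nabla\xi\|_\infty\|\xi\|_\infty+C\|\xi\|_\infty^{\min(r,2)}\leq C\|\xi\|_\infty^{2-1/r}\leq CR_j^{-r'(2-1/r)} .\]
For (2), use \eqref{Eq:class}. In (3) there are three errors. The first is $O(\eta)$. The
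second is that of \cref{L:test}(iii), which is $O(R^{1-2r})$ for fixed $\nu$. The third
comes from cells of finer scales which change their activity, and is
$O(\alpha\nu^{-r}R_j^{-r})$. This proves the claim.

Measure defects in the $L^2$ norm, rescaled as in the definition of $\|\cdot\|_{R_j}$. The
squares of the norms of these defects are then $o(D_j)$. Apply \cref{L:regression} to
$\mathcal{S}$, and put
\[\xi^c=\sum_{\eps'\in\mathcal{S}}m_c(\eps')\,(f^{\eps'}-f^\eps).\]
The defect of $(\xi^c,Pe_c)$ is the same linear combination of the defects above. So
\[\sum_c\|\xi^c\|_{R_j}^2\leq8C_2D_j,\qquad\sum_c\|\text{defect of }(\xi^c,Pe_c)\|^2=o(D_j),\qquad
\sum_c|Pe_c-e_c|^2\leq\mu D_j .\]
By Markov's inequality, at least half of the cells $c$ of scale $j$ are active and
satisfy
\begin{equation}\label{Eq:response}
\|\xi^c\|_{R_j}^2\leq80C_2,\qquad\|\text{defect of }(\xi^c,Pe_c)\|=o(1),\qquad|Pe_c-e_c|^2\leq10\mu .
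\end{equation}

Thus, for at least a quarter of all pairs $(j,x)$, the scale $j$ is good and $x$ lies in
such a cell. Let $\ell\to\infty$ slowly with $\nu$. By \cref{L:resonance}, for large $\nu$ one of
these pairs is nonresonant. Fix it, and write $\Lambda=R_j$, $x_\nu=x$ and $\xi=\xi^c$.

\medskip\noindent
{\bf Step 3. The limit leaf.}
Take limits along a nonprincipal ultrafilter on the values of $\nu$. Consider the
paths $w$ starting at $Q$ which are defined at $x_\nu$, and for which the limits of all the
points visited lie in the open sets $U_2$. Call two of them \emph{equivalent} if they
end at the same vertex of $K$ and $\Lambda|w(x_\nu)-w'(x_\nu)|$ has a finite limit. In that
case, the closed path ${w'}^{-1}w$ is defined at $x_\nu$ and does not satisfy condition (a)
of nonresonance. It therefore satisfies (b), so that
\[\lim\Lambda|w(x_\nu)-w'(x_\nu)|=0,\qquad\lim Dw(x_\nu)=\lim Dw'(x_\nu).\]

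We define a semi-simplicial set $\mathcal{L}$ over $K$. Its vertices are the equivalence
classes. A vertex $y=[w]$ has a sequence of positions $y_\nu=w(x_\nu)$, well defined up
to $o(1/\Lambda)$, and a matrix $A_y=\lim Dw(x_\nu)\in\mathrm{SL}_n(\R)$. A simplex of $\mathcal{L}$ is a
simplex of $K$, together with a vertex $y$ over its initial vertex, such that the
images of $y_\nu$ along the simplex have limits in the sets $U_2$. Each vertex has at most
one outgoing and one incoming edge over each edge of $K$. Let $o$ be the class of the
empty path, and let $d(y)$ be the graph distance from $o$. We have $\|A_y^{-1}\|\leq C^{d(y)}$.

For a coefficient $\varphi$ of the filling put $\varphi(y)=\lim\varphi(y_\nu)$; this is well defined
because the coefficients are uniformly Lipschitz. If $\varphi(y)\neq0$, then the simplex
carrying $\varphi$ lifts to $\mathcal{L}$ at $y$, by condition (1) in the definition of a type. So
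$\Theta$ lifts to a locally finite chain $\Theta_{\mathcal{L}}$ with bounded coefficients. Evaluate
\eqref{Eq:filling} at the points $y_\nu$ and pass to the limit. We find that
\begin{equation}\label{Eq:leaf}
\partial\Theta_{\mathcal{L}}=\sum_{y\text{ over }Q}\chi(y)\big((b,a)_y-(a,b)_y\big)
+(\text{triangles whose second edge is inert}).
\end{equation}
For the zeroth faces we have used the following: $\lim((f_e)_*\varphi)(y'_\nu)$ equals $\varphi(y)$
if $\mathcal{L}$ has an edge from $y$ to $y'$ over $e$, and equals zero if there is no such $y$.

For the edge of $\mathcal{L}$ over $e$ which starts at $y$, define
\[X_{e,y}(t)=\lim\alpha^{-1}\Lambda^r\,\xi_e(y_\nu+t/\Lambda),\qquad t\in\R^n,\]
the limit being weak in $H^1$ of every ball. For distinct vertices over the same
vertex of $K$, the distance between the positions, multiplied by $\Lambda$, tends to
infinity. So \eqref{Eq:response} and lower semicontinuity give
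\begin{equation}\label{Eq:l2}
\sum_{e,y}\|X_{e,y}\|_{H^1(\R^n)}^2<\infty .
\end{equation}

We now use the fact that the defect tends to zero. By part (2), $X_{e,y}=0$ for inert
$e$. In the rescaled coordinates, the map belonging to an edge from $y$ to $y'$ converges
in $C^1$, on every ball, to $A_{y'}A_y^{-1}$. So, for a triangle of $\mathcal{L}$ whose vertices
have matrices $A_0,A_1,A_2$, part (1) gives
\begin{equation}\label{Eq:cocycle}
X_{02}(t)=X_{12}(A_1A_0^{-1}t)+A_2A_1^{-1}X_{01}(t).
\end{equation}
Finally, put $t_0=\lim\Lambda(x_\nu-x_c)$. Let $X^0_{a,o}=u(\,\cdot+t_0)$ and $X^0_{b,o}=v(\,\cdot+t_0)$,
and let $X^0_{a,y}=X^0_{b,y}=0$ for $y\neq o$. The bumps of one scale have disjoint supports,
so part (3) and the last inequality in \eqref{Eq:response} give
\begin{equation}\label{Eq:data}
\sum_y\Big(\|X_{a,y}-X^0_{a,y}\|_{H^2}^2+\|X_{b,y}-X^0_{b,y}\|_{H^2}^2\Big)\leq C\mu ,
\end{equation}
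where $C$ depends only on $u$ and $v$. On $W$, the maps $a$ and $b$ move points by $o(1/\Lambda)$.
Hence, their edges at $o$ are loops. Also, $A_o=1$ and $\chi(o)=1$.

\medskip\noindent
{\bf Step 4. The flux.}
Replace $\psi$ by $\psi(\,\cdot+t_0)$. To the edge over $e$ from $y$ to $y'$ assign the vector
\[S(e,y)=A_{y'}^{-1}\int X_{e,y}(A_yt)\,\psi(t)\,dt .\]
By \eqref{Eq:cocycle}, we have $S_{02}=S_{01}+S_{12}$ on every triangle. So $S$ is a
$1$-cocycle on $\mathcal{L}$, and its cup square
\[\Phi=S_{01}\wedge S_{12}\ \in\Lambda^2\R^n\]
is a $2$-cocycle. In the notation of \cref{L:wedge},
\[S_{01}=S_{A_1}(X_{01}\circ A_0A_1^{-1}),\qquad S_{12}=S_{A_1}(A_1A_2^{-1}X_{12}).\]
The matrices $A_0A_1^{-1}$ and $A_1A_2^{-1}$, and their inverses, are bounded in terms of
the type. Therefore, on a triangle starting at $y$,
\begin{equation}\label{Eq:bounds}
|\Phi|\leq C\|X_{01}\|_{H^2}\|X_{12}\|_{H^2},\qquad
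|\Phi|\leq C\,(1+d(y))\,\|X_{01}\|_{H^1}\|X_{12}\|_{H^1},
\end{equation}
with $C$ independent of $\mu$.

The cocycle $\Phi$ vanishes on triangles whose second edge is inert. By \eqref{Eq:leaf},
\eqref{Eq:data} and the first bound in \eqref{Eq:bounds}, the sum
$\langle\Phi,\partial\Theta_{\mathcal{L}}\rangle$ converges absolutely, and
\[\langle\Phi,\partial\Theta_{\mathcal{L}}\rangle=-2\Big(\int\psi u\Big)\wedge\Big(\int\psi v\Big)+O(\sqrt\mu),\]
where the integrals are those of \eqref{Eq:independent} and the implied constant does
not depend on $\mu$. We choose $\mu$ so small that this is nonzero.

On the other hand, for $m\geq1$ put
\[h_m(y)=\max\Big(0,\ 1-\sum_{m<i\leq d(y)}\frac1i\Big).\]
This function has finite support, since the harmonic series diverges. Let $h_m\Phi$ be
the cochain obtained by multiplying $\Phi$ by the value of $h_m$ at the initial vertex. As
$\Phi$ is a cocycle, the coboundary of $h_m\Phi$ on a $3$-simplex with vertices
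$y_0,\dots,y_3$ is $(h_m(y_1)-h_m(y_0))\,\Phi(y_1,y_2,y_3)$. The first factor is
$O(1/(1+d(y_1)))$, and it vanishes unless $d(y_1)\geq m$. Each edge of $\mathcal{L}$ lies in a
bounded number of simplices. So the second bound in \eqref{Eq:bounds} gives
\[|\langle h_m\Phi,\partial\Theta_{\mathcal{L}}\rangle|\leq C\sum_{d(y)\geq m-1}\ \sum_e\|X_{e,y}\|_{H^1}^2 .\]
Let $m\to\infty$. The right hand side tends to zero by \eqref{Eq:l2}, and the left hand
side tends to $|\langle\Phi,\partial\Theta_{\mathcal{L}}\rangle|\neq0$. This is a contradiction.
\end{proof}

\section{The homotopy group in degree $n+2$}\label{S:Main}

We now combine infinitely many test pairs into one cycle.

\begin{prop}\label{P:cycle}
Let $Y\subset H_2(\E^r;C_c^1)$ be countable. There is an integral $2$-cycle $z$ of $G^r$ such
that $[z\otimes\chi]$ is not in the real span of $Y$ and the image of $H_2(\E^s;C^1_c)$.
\end{prop}

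\begin{proof}
Represent the elements of $Y$ by cycles, and let $\mathcal{Y}$ be the set of morphisms which
occur in them. Enumerate the types as $T_1,T_2,\dots$. Take $k_0$ and $\epsilon_0$ from
\cref{L:Baire}, and then $N$ from \cref{L:commutator}. Choose disjoint closed balls
$B_k\subset B'$ shrinking to a point, and a cube $W_k$ in the interior of each.

We choose inductively test pairs $(a_k,b_k)$ supported in $W_k$, and numbers $\eta_k>0$.
Put $\theta_k=2^{-k}\min(1,\eta_1,\dots,\eta_{k-1})$. By \cref{P:key}, \cref{L:test} and
\cref{L:commutator}, with $\theta$ small and $R$ large, we can arrange the following.
\begin{itemize}
\item[(i)] No pair within uniform distance $\eta_k$ of $(a_1\cdots a_k,b_1\cdots b_k)$ has a
filling of type $T_k$.
\item[(ii)] The maps $a_k$ and $b_k$ are within $\theta_k$ of the identity in $C^r$.
\item[(iii)] We have $[a_k,b_k]=\prod_{i=1}^N[g_{ik},h_{ik}]\cdot\fl{\beta_k}$, with everything
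supported in $B_k$, with $g_{ik}$ and $h_{ik}$ within $\theta_k$ of the identity in $C^s$, and
with $\|\beta_k\|_{C^{k_0}}\leq\epsilon_0$.
\end{itemize}
The infinite products $a=\prod_ka_k$ and $b=\prod_kb_k$ lie in $G^r$. By (i) and the choice
of the $\theta_k$, the pair $(a,b)$ has no filling at all. The products $g_i=\prod_kg_{ik}$ and
$h_i=\prod_kh_{ik}$ lie in $G^s$, and since the balls are disjoint,
\[[a,b]=\prod_{i=1}^N[g_i,h_i]\cdot\lim_{k\to\infty}\fl{\beta_1+\dots+\beta_k}.\]
By \cref{L:Baire}, $[a,b]\in[G^s,G^s]$. So there is an integral $2$-chain $z'$ of $G^s$ whose
boundary is the $1$-simplex $([a,b])$. Then,
\[z=(b,a)-(a,b)-(ba,[a,b])+z'\]
is a cycle. Its terms, other than the first two, have an inert second edge. If
$[z\otimes\chi]$ were in the stated span, a chain realizing the relation would be a filling
of $(a,b)$.
\end{proof}

\begin{theorem}\label{T:homotopy}
Let $n\geq3$ and $1<r<s\leq\infty$. Then, the cokernel of
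$\pi_{n+2}\sing(\stack{V}^s)\to\pi_{n+2}\sing(\stack{V}^r)$ has uncountable rank.
\end{theorem}

\begin{proof}
We may assume $s<2r-1$. Suppose that the rank is countable. Then there is a
countable set $Y$ such that $\kappa$ maps every spherical class into the real span of $Y$
and the image of $H_2(\E^s;C_c^1)$. By \cref{P:sphere}, this span contains $[z\otimes\chi]$ for
every integral $2$-cycle $z$ of $G^r$. This contradicts \cref{P:cycle}.
\end{proof}

\begin{cor}
For $n\geq3$ and $1<r<\infty$, the group $\pi_{n+2}(F\Gamma^r)$ has uncountable rank. In
particular, $F\Gamma^r\to K(\R,n)$ is not injective on $\pi_{n+2}$.
\end{cor}

\begin{proof}
The homotopy groups of $B\mathrm{SL}_n(\R)$ are countable.
\end{proof}

\begin{theorem}\label{T:groups}
Let $(M,\omega)$ be an $n$-manifold with a volume form, $n\geq3$, and let $1<r<\infty$. Then,
the diffeomorphisms supported in a ball contribute a subspace of uncountable
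dimension to $H_2(\Diff_c^r(M,\omega);\Q)$.
\end{theorem}

\begin{proof}
After multiplying $\omega$ by a constant, there is a volume-preserving chart $Q\to M$. It
identifies $G^r$ with a subgroup of $\Diff_c^r(M,\omega)$. Let $\E'$ be the category whose
objects are the boxes and the open subsets of $M$, and whose morphisms are the $C^r$
embeddings which preserve the volume forms. For an object $V$, the comma category
$\E^r/V$ is equivalent to a basis of open sets of $V$. By \cref{L:resolution}, the derived
left Kan extension of $C_c^1$ along $\E^r\to\E'$ is $C^1_c$. Hence,
$H_2(\E^r;C_c^1)\cong H_2(\E';C_c^1)$.

Let $y$ be a $2$-cycle of $\Diff_c^r(M,\omega)$, and let $\chi_y\in C_c^1(M)$ equal $1$ near the
supports of the diffeomorphisms in $y$. The class of $y\otimes\chi_y$ does not depend on $\chi_y$.
Indeed, the difference $\varphi$ of two choices is supported in an open set which these
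diffeomorphisms fix pointwise, and prefixing the inclusion of that set to $y$ gives a
chain with boundary $y\otimes\varphi$. So we have a homomorphism
\[H_2(\Diff_c^r(M,\omega);\Q)\to H_2(\E';C_c^1)\cong H_2(\E^r;C_c^1).\]
It takes a cycle $z$ of $G^r$ to $[z\otimes\chi]$, because the chart is a natural transformation
between the two functors from $G^r$ to $\E'$. By \cref{P:cycle}, these classes do not lie
in a subspace of countable dimension.
\end{proof}

\begin{rem}\label{R:smooth}
The bounds in Step 1 of \cref{P:key} come from comparing a pair with fillings of the
same finite regularity. For $r=\infty$, the fillings of a bounded family in $C^{k'}$ might
be bounded only in $C^k$, with $k$ much smaller than $k'$. They are then too numerous
for \cref{L:cover} to apply at the amplitude of the test pair. For $r=1$, the
commutator of a test pair is no longer smoother than the pair itself, and
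\cref{L:commutator} gives nothing. We do not know whether $\pi_{n+2}(F\Gamma^r)$ vanishes in
either case.
\end{rem}

\end{document}
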